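\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{remark}[lemma]{Remark}
\newmdtheoremenv{result}{Result}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\KL}[2]{\mathrm{KL}(#1\,\|\,#2)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Omt}{\widetilde{\Omega}}
\newcommand{\Tht}{\widetilde{\Theta}}

\title{Tight Communication-Approximation Tradeoff for\\ Distributed and Multi-Pass Streaming PCA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider principal component analysis (PCA) on points in $\R^d$ that are split between two machines or arrive in a stream. Krylov methods approximate the largest variance, and a direction attaining it, to relative error $\eps$. They use $\Ot(d/\sqrt{\eps})$ bits of communication, or $\Ot(1/\sqrt{\eps})$ passes and $\Ot(d)$ space. Their optimality was known for algorithms that see the data only through matrix-vector products.

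We prove that they are optimal among \emph{all} algorithms. For every $d^{-2/3}\le\eps\le 1/400$, the randomized communication complexity of PCA is $\Tht(d/\sqrt{\eps})$, with no limit on the number of rounds. Hence streaming algorithms with $\Ot(d)$ space need $\Tht(1/\sqrt{\eps})$ passes. The same instances give a tight bound of $\Tht(d\sqrt{\kappa})$ for additively shared positive definite linear systems with condition number $\kappa\le d^{2/3}$. They also give an $\Omt(d^{4/3})$ lower bound for minimizing the sum of two convex functions to inverse-polynomial accuracy.
\end{abstract}

\section{Introduction}

\emph{Principal component analysis} (PCA) is among the most widely used primitives in data analysis. In its basic form, the input is a list of points $a_1,\ldots,a_n\in\R^d$, and the task is to find the largest eigenvalue $\lambda_1(\Sigma)$ of $\Sigma=\sum_j a_ja_j^\top$ together with a corresponding direction. A unit vector $v$ is an $\eps$-approximate solution if $v^\top\Sigma v\ge(1-\eps)\lambda_1(\Sigma)$. The power method finds one with $\Ot(1/\eps)$ multiplications by $\Sigma$. Krylov methods, such as the Lanczos method, need only $\Ot(1/\sqrt{\eps})$~\cite{KW92,MM15}.

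On large inputs, the dominant cost is often that of moving the data. If the points arrive in a stream, a multiplication by $\Sigma$ takes one pass and $\Ot(d)$ space. If they are split between two machines, it takes $\Ot(d)$ bits of communication. Krylov methods therefore solve PCA with $\Ot(d/\sqrt{\eps})$ bits in total.

Simchowitz, El Alaoui and Recht~\cite{SER18} showed that the square-root dependence is optimal for algorithms that access the matrix through a matrix-vector oracle. Later work did the same for linear regression~\cite{BHSW20} and low-rank approximation~\cite{BN23}. A machine that holds part of the data, however, is not an oracle. It may factor, sparsify or sketch its part and send any function of it. This freedom can help: for the weaker Frobenius-norm version of PCA, sketching moves the dependence on $\eps$ into an additive term~\cite{BWZ16}. For unrestricted algorithms, strong lower bounds are known in a single pass~\cite{DKS19,PX24}. With unrestricted interaction and inverse-polynomial accuracy, the bounds we know of are all nearly linear in $d$. They come from set disjointness or from the length of the answer.

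The same gap is an old one in convex optimization. In 1987, Tsitsiklis and Luo~\cite{TL87} asked how many bits two machines must exchange to minimize the sum of their convex functions in $d$ variables. At inverse-polynomial accuracy, their bounds are $\Omt(d)$ and $\Ot(d^2)$. Later lower bounds restrict the form of the algorithm~\cite{AS15}, concern exact solutions~\cite{VWW20}, or are nearly linear in $d$ per machine~\cite{KA21,GLPSWY24}.

This leaves a basic question open. \emph{Must the factors $d$ and $1/\sqrt{\eps}$ multiply, or can PCA be solved with $\Ot(d)+\mathrm{poly}(1/\eps)$ bits, or even with $\Ot(d)$ space and polylogarithmically many passes?}

\subsection{Our Contributions}

We show that the two factors multiply.

\begin{result}[Main result, formalized as Theorems~\ref{thm:lower} and~\ref{thm:upper}]\label{res:pca}
For $d^{-2/3}\le\eps\le1/400$, the randomized communication complexity of $\eps$-approximate PCA is $\Tht(d/\sqrt{\eps})$. Every $p$-pass streaming algorithm needs $\Omt(d/(p\sqrt{\eps}))$ space. The bounds hold both for finding the direction and for estimating the eigenvalue alone.
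\end{result}

Thus, with $\Ot(d)$ space, the optimal number of passes is $\Tht(1/\sqrt{\eps})$. The lower bound also has a gap-dependent form: under the promise of a relative eigengap $\gamma\in[d^{-2/3},1/\ln d]$, approximating the top eigenvector takes $\Omt(d/\sqrt{\gamma})$ bits.

Since eigenvalues can be approximated by solving linear systems, we obtain lower bounds for those as well.

\begin{result}[Formalized as Theorems~\ref{thm:solve} and~\ref{thm:convex}]\label{res:solve}
Suppose two players hold symmetric matrices $M_1$ and $M_2$ whose sum is positive definite with condition number $\kappa\in[160,d^{2/3}]$. Solving $(M_1+M_2)x=r$ to inverse-polynomial accuracy takes $\Tht(d\sqrt{\kappa})$ bits. Minimizing the sum of two convex Lipschitz functions on $[0,1]^d$ to inverse-polynomial accuracy takes $\Omt(d^{4/3})$ bits.
\end{result}

The first bound matches Chebyshev iteration. The second is, to our knowledge, the first polynomially superlinear lower bound for the problem of Tsitsiklis and Luo at this accuracy.

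\begin{remark}[What remains open]
As in~\cite{SER18}, our tight bounds require the dimension to be polynomially large in $1/\eps$. For $\eps<d^{-2/3}$ we prove only $\Omt(d^{4/3})$, against an upper bound of $\Ot(\min\{d/\sqrt{\eps},d^2\})$. For convex minimization we do not close the gap between $d^{4/3}$ and $d^2$. Our streaming bounds are for adversarially ordered points.
\end{remark}

\subsection{Technical Overview}

We start from the method that Assadi~\cite{Assadi17} used for multi-pass set cover and maximum coverage. He gives the players $m$ independent pairs of sets. Each pair is a \emph{decoy} that narrowly misses being a good solution, except possibly for one planted pair at a hidden index. Telling a decoy from a planted pair costs $t$ bits of information. A direct-sum argument in the style of~\cite{BJKS04}, carried out on the all-decoy distribution, then gives a bound of $\Omega(mt)$. For maximum coverage, each pair encodes a gap-Hamming instance~\cite{CR11} and $t=1/\eps^2$.

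This plan suits eigenvalues, because the top eigenvalue of a block-diagonal matrix is the maximum over its blocks. With blocks of size $b$ we have $m=d/b$, so the bound would be $d/(b\eps^2)$. The obvious encoding of a gap-Hamming instance, as the length of a vector, needs $b\approx1/\eps^2$ and yields only $\Omega(d)$.

Our main observation is that a much smaller block suffices. Each player fills a symmetric $b\times b$ matrix with Gaussian entries. In a decoy block the two matrices are independent, and in the planted block corresponding entries have correlation $\rho=\Theta(\eps)$. In both cases the sum is a Gaussian orthogonal ensemble (GOE) matrix, and planting multiplies its scale by $\sqrt{1+\rho}$. The top eigenvalue of such a matrix has relative fluctuations of order $b^{-2/3}$, well below the $b^{-1/2}$ given by general Gaussian concentration. So $b\approx\eps^{-3/2}$ is enough for the planted block to stand out, and the bound becomes
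\[
\frac{d}{b}\cdot\frac1{\eps^2}\;\approx\;\frac{d}{\sqrt{\eps}}.
\]

It remains to show that a block costs $\Omega(1/\rho^2)$ information \emph{under the decoy distribution}. The same issue arises in~\cite{Assadi17}, where it is handled with the information odometer of~\cite{BW15}. For Gaussian inputs we give a short direct proof from Talagrand's transportation inequality.

Result~\ref{res:solve} follows by shifted inverse iteration~\cite{GHJKMNS16}, which~\cite{BHSW20} used for the same purpose in the oracle model. An auxiliary variable then makes each player's function convex, at the price of squaring the condition number.

\section{Preliminaries}

\paragraph{Notation.} We write $[m]=\{1,\ldots,m\}$. The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector and the operator norm of a matrix. The eigenvalues of a symmetric matrix are $\lambda_1\ge\lambda_2\ge\cdots$. The standard Gaussian measure on $\R^N$ is $\Gamma$. Throughout, $d$ is sufficiently large, and a tilde hides factors polylogarithmic in $d$. Mutual information $\II$ and relative entropy $\mathrm{KL}$ are measured in nats. Appendix~\ref{app:tools} lists the standard facts we use about them.

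\paragraph{Concentration bounds.} A $b\times b$ \emph{GOE matrix} $H$ is symmetric, with independent entries on and above the diagonal. They are $N(0,1)$ above the diagonal and $N(0,2)$ on it. Put $\bar H=H/(2\sqrt b)$.

\begin{proposition}[{\cite[Theorem 1]{LR10}}]\label{prop:tails}
There is a constant $K_0$ such that for all $b\ge1$ and $0<t\le1$,
\[
\PP\big(\lambda_1(\bar H)\ge1+t\big)\le K_0e^{-bt^{3/2}/K_0},\qquad
\PP\big(\lambda_1(\bar H)\le1-t\big)\le K_0e^{-b^2t^3/K_0}.
\]
\end{proposition}

The next statement is needed only for the gap-dependent bound. It holds because $b^{2/3}(\lambda_1(\bar H)-\lambda_2(\bar H))$ converges in distribution to an almost surely positive random variable~\cite{RRV11}.

\begin{proposition}\label{prop:gap}
There are constants $c_0,b_0>0$ such that, for $b\ge b_0$, we have $\lambda_1(\bar H)-\lambda_2(\bar H)\ge c_0b^{-2/3}$ with probability at least $0.99$.
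\end{proposition}

Our iterative procedures start from a random integer vector.

\begin{fact}\label{fact:start}
Let $u\in\R^d$ be a unit vector and let $g$ be uniform in $\{-d,\ldots,d\}^d$. Then $\|g\|\le d^{3/2}$, and $|\ip ug|\ge1$ with probability $1-o(1)$.
\end{fact}
\begin{proof}
Some coordinate has $|u_j|\ge d^{-1/2}$. Given the other coordinates of $g$, at most $2\sqrt d+1$ of the $2d+1$ values of $g_j$ give $|\ip ug|<1$.
\end{proof}

\subsection{Communication Complexity}

We use the two-player model with public randomness and any number of rounds. The \emph{cost} of a protocol is the maximum number of bits exchanged. Its answer is a function of the transcript and the public coins, and must be correct with probability at least $2/3$ on every valid input. By truncating the protocol, we may assume that the cost bound also holds on inputs that violate a promise.

In a deterministic protocol, the inputs that produce a given transcript form a rectangle. Consequently, if the two inputs are independent, they stay independent after conditioning on the transcript.

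A streaming algorithm reads its answer from its final memory state. One that makes $p$ passes with $s$ bits of space yields a protocol of cost $2ps$: Alice's points precede Bob's, and each player sends the memory state after processing their part.

\subsection{The Correlation Detection Problem}

Let $0<\rho<1$. Vectors $G,G'\in\R^N$ are \emph{$\rho$-correlated} if $G\sim\Gamma$ and $G'=\rho G+\sqrt{1-\rho^2}\,Z$ for an independent $Z\sim\Gamma$. Their joint density with respect to $\Gamma\otimes\Gamma$ is
\begin{equation}\label{eq:mehler}
\Lambda(x,y)=(1-\rho^2)^{-N/2}\exp\left(\frac{2\rho\ip xy-\rho^2\|x\|^2-\rho^2\|y\|^2}{2(1-\rho^2)}\right).
\end{equation}
In \emph{correlation detection}, the Gaussian form of the gap-Hamming problem, two players must tell a $\rho$-correlated pair from an independent pair. This takes $\Omega(1/\rho^2)$ bits for every $N$~\cite{CR11,HLPS19}. Dagan and Shamir~\cite{DS18} study a related problem in which the correlation is at a hidden location.

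We need a version that charges information under the independent distribution. It rests on the lemma below, in which $\mu$ and $\nu$ will be the laws of the players' vectors given a transcript. The lemma is close in spirit to the improved reverse hypercontractivity of Nakamura and Tsuji~\cite{NT24}. Its useful feature is that the only term of first order in $\rho$ is an inner product of means, which will average to zero over transcripts.

\begin{lemma}\label{lem:transport}
Let $\mu,\nu$ be probability measures on $\R^N$ with bounded densities with respect to $\Gamma$, and with means $\bar\mu,\bar\nu$. Then
\[
\ln\E_{\mu\otimes\nu}[\Lambda]\;\ge\;\frac{\rho\ip{\bar\mu}{\bar\nu}-2\rho^2\big(\KL\mu\Gamma+\KL\nu\Gamma\big)}{1-\rho^2}.
\]
\end{lemma}
\begin{proof}
Take the couplings of $\Gamma$ with $\mu$ and with $\nu$ from Fact~\ref{fact:gauss}(1). Draw a $\rho$-correlated pair $(G,G')$. Then draw $X$ given $G$ from the first coupling and, independently, $Y$ given $G'$ from the second. Thus $X\sim\mu$, $Y\sim\nu$, and $X-G-G'-Y$ is a Markov chain. Put $u=X-G$ and $v=Y-G'$. Then $\E u=\bar\mu$, $\E v=\bar\nu$, and
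\[
S:=\E\|u\|^2+\E\|v\|^2\le2\big(\KL\mu\Gamma+\KL\nu\Gamma\big).
\]

The relative entropy of the law of $(X,Y)$ with respect to $\mu\otimes\nu$ is $\II(X:Y)$. By data processing, this is at most $\II(G:G')=-\frac N2\ln(1-\rho^2)$. Fact~\ref{fact:info}(1) and~\eqref{eq:mehler} now give
\begin{equation}\label{eq:variational}
\ln\E_{\mu\otimes\nu}[\Lambda]\;\ge\;\E\ln\Lambda(X,Y)-\II(X:Y)\;\ge\;
\frac{2\rho\,\E\ip XY-\rho^2\big(\E\|X\|^2+\E\|Y\|^2\big)}{2(1-\rho^2)}.
\end{equation}

Let $\beta=\E\ip uG+\E\ip v{G'}$. Since $\E[G'\mid G,X]=\rho G$ and $\E[G\mid G',Y]=\rho G'$, we have
\[
\E\ip XY=\rho N+\rho\beta+\E\ip uv,\qquad \E\|X\|^2+\E\|Y\|^2=2N+2\beta+S.
\]
The terms in $N$ and $\beta$ cancel, so the numerator in~\eqref{eq:variational} equals $2\rho\,\E\ip uv-\rho^2S$.

Finally, let $\phi(G)=\E[u\mid G]$ and $\psi(G')=\E[v\mid G']$. The Markov property gives $\E\ip uv=\E\ip{\phi(G)}{\psi(G')}$. By Fact~\ref{fact:gauss}(2) and Jensen's inequality,
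\[
\E\ip uv\ge\ip{\bar\mu}{\bar\nu}-\rho\sqrt{\E\|u\|^2\,\E\|v\|^2}\ge\ip{\bar\mu}{\bar\nu}-\rho S/2.
\]
Hence the numerator is at least $2\rho\ip{\bar\mu}{\bar\nu}-2\rho^2S$, and the bound on $S$ completes the proof.
\end{proof}

\section{The Communication-Approximation Tradeoff for PCA}

Alice and Bob hold matrices $P$ and $Q$ whose rows are the data points. Each matrix has $d$ columns, $\mathrm{poly}(d)$ rows, and integer entries of $O(\log d)$ bits. Let $\Sigma=P^\top P+Q^\top Q$. An output vector may be given unnormalized; we always regard it as scaled to unit length.

\begin{theorem}\label{thm:lower}
Let $0<\eps\le1/400$. Each of the following tasks requires
\[
\Omega\left(\min\left\{\frac{d}{\sqrt{\eps}\,\log d},\ \Big(\frac d{\log d}\Big)^{4/3}\right\}\right)
\]
bits of communication:
\begin{enumerate}
\item[(a)] finding a number $\hat\lambda$ with $|\hat\lambda-\lambda_1(\Sigma)|\le\eps\lambda_1(\Sigma)$;
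\item[(b)] finding a unit vector $v$ with $v^\top\Sigma v\ge(1-\eps)\lambda_1(\Sigma)$.
\end{enumerate}
Moreover, for $d^{-2/3}\le\gamma\le1/\ln d$, the following task requires $\Omega\big(d/(\sqrt\gamma\log^{4/3}d)\big)$ bits:
\begin{enumerate}
\item[(c)] given that $\Sigma\ne0$ and $\lambda_2(\Sigma)\le(1-\gamma)\lambda_1(\Sigma)$, finding a unit vector $v$ with $\ip vu^2>1/2$, where $u$ is the top unit eigenvector of $\Sigma$.
\end{enumerate}
The same bounds hold for the product of the passes and the space of a streaming algorithm.
\end{theorem}

\begin{theorem}\label{thm:upper}
For $d^{-2}\le\eps\le1/2$, tasks (a) and (b) can be solved with probability $1-o(1)$ in $O(\log^2d/\sqrt{\eps})$ passes and $O(d\log d)$ bits of space. Hence they can be solved with $O(d\log^3d/\sqrt{\eps})$ bits of communication.
\end{theorem}

Theorem~\ref{thm:upper} is essentially known~\cite{KW92,MM15,MMS18}. We prove it only to confirm that the upper bound holds for bits as well as for real numbers. Section~\ref{sec:dist} defines the hard distribution, Section~\ref{sec:direct} gives the direct-sum argument, and Section~\ref{sec:proof} deduces Theorem~\ref{thm:lower}. Section~\ref{sec:alg} proves Theorem~\ref{thm:upper}.

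\paragraph{Notation.} Let $K\ge1$ be a sufficiently large constant, depending only on $K_0$, and let $\delta_{\min}=(8K\ln d/d)^{2/3}$. Call $\delta$ \emph{admissible} if it is a power of $1/2$ and $\delta_{\min}\le\delta\le1/20$. For admissible $\delta$, set
\[
\rho=10\delta,\qquad b=\lceil K\delta^{-3/2}\ln d\rceil,\qquad m=\lfloor d/b\rfloor,\qquad N=b(b+1)/2.
\]
Then $\rho\le1/2$ and $b\le d/4$. It follows that $m\ge4$ and
\begin{equation}\label{eq:count}
\frac m{\rho^2}=\Omega\left(\frac d{\sqrt\delta\,\log d}\right).
\end{equation}

\subsection{A Hard Input Distribution for PCA}\label{sec:dist}

Index the coordinates of $x\in\R^N$ by pairs $1\le j\le k\le b$. Let $W(x)$ be the symmetric $b\times b$ matrix with
\[
W(x)_{jk}=\frac{x_{jk}}{\sqrt{8b}}\quad(j<k),\qquad W(x)_{jj}=\frac{\sqrt2\,x_{jj}}{\sqrt{8b}}.
\]
The map $W$ is linear. If $x\sim N(0,\sigma^2I)$, then $W(x)$ is distributed as $(\sigma/\sqrt2)\bar H$.

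\begin{mdframed}
\textbf{Distributions $\D_0,\D_1,\ldots,\D_m$.}
\begin{itemize}
\item Draw $m$ mutually independent pairs $(X_j,Y_j)\in\R^N\times\R^N$.
\begin{itemize}
\item In $\D_0$, every pair is a \emph{decoy}, drawn from $\Gamma\otimes\Gamma$.
\item In $\D_i$ for $i\in[m]$, pair $i$ is $\rho$-correlated and all other pairs are decoys.
\end{itemize}
\item Alice receives $X=(X_1,\ldots,X_m)$. She forms the $d\times d$ block-diagonal matrix $\mathrm{diag}(W(X_1),\ldots,W(X_m),0)$ and rounds each entry to the nearest multiple of $d^{-4}$. Call the result $A$.
\item Bob receives $Y=(Y_1,\ldots,Y_m)$ and forms $B$ in the same way.
\end{itemize}
\end{mdframed}

The planted block is visible in the spectrum of $A+B$.

\begin{lemma}\label{lem:spectrum}
Under each of $\D_0,\ldots,\D_m$, the following hold together with probability at least $1-6/d$:
\begin{enumerate}
\item[(i)] $\|A\|,\|B\|\le3/4$;
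\item[(ii)] every decoy block of $A+B$ has largest eigenvalue at most $1+\delta$;
\item[(iii)] the planted block of $A+B$, if there is one, has largest eigenvalue in $[1+3\delta,1+7\delta]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:tails} with $t=\delta/2$. Since $bt^{3/2}\ge(K/3)\ln d$, both tail probabilities are at most $d^{-2}$ for large $K$. Note that $-\bar H$ has the same law as $\bar H$. We exclude at most $5m+1\le6d$ tail events below. Rounding changes each player's matrix by at most $d^{-3}$ in norm, and $2d^{-3}\le\delta/2$.

Each $W(X_j)$ and $W(Y_j)$ is distributed as $\bar H/\sqrt2$. So $\|A\|,\|B\|\le(1+t)/\sqrt2+d^{-3}\le3/4$.

For a decoy, $X_j+Y_j\sim N(0,2I)$, so $W(X_j)+W(Y_j)$ is distributed as $\bar H$. After rounding, its largest eigenvalue is at most $1+t+\delta/2=1+\delta$.

For the planted pair, $X_i+Y_i\sim N(0,2(1+\rho)I)$, so the block is distributed as $\sqrt{1+10\delta}\,\bar H$ before rounding. For $\delta\le1/20$ we have $1+4.4\delta\le\sqrt{1+10\delta}\le1+5\delta$. After rounding, the largest eigenvalue therefore lies between
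\[
(1+4.4\delta)(1-\delta/2)-\delta/2\ge1+3\delta\quad\text{and}\quad(1+5\delta)(1+\delta/2)+\delta/2\le1+7\delta.\qedhere
\]
\end{proof}

We call an input \emph{typical} if it satisfies (i)--(iii).

\subsection{The Lower Bound for the Distributions $\D_0,\ldots,\D_m$}\label{sec:direct}

We now show that a short protocol cannot notice the planted block. As in~\cite{Assadi17}, all information is measured under the all-decoy distribution, where no block is special.

\begin{lemma}\label{lem:direct}
Consider a deterministic protocol of cost $C$ on inputs $(X,Y)$, and let $\Pi_i$ be the law of its transcript under $\D_i$. Then
\[
\sum_{i=1}^m\KL{\Pi_0}{\Pi_i}\le2\rho^2C.
\]
\end{lemma}
\begin{proof}
Let $\Pi$ be the transcript. All expectations and information quantities in this proof refer to $\D_0$. Fix $i\in[m]$. For a transcript $\tau$ with $\Pi_0(\tau)>0$, let $\mu_\tau$ and $\nu_\tau$ be the laws of $X_i$ and $Y_i$ given $\Pi=\tau$. Their densities with respect to $\Gamma$ are at most $1/\Pi_0(\tau)$. By the rectangle property, the conditional law of $(X_i,Y_i)$ is $\mu_\tau\otimes\nu_\tau$.

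The density of $\D_i$ with respect to $\D_0$ is $\Lambda(X_i,Y_i)$, so
\[
\frac{\Pi_i(\tau)}{\Pi_0(\tau)}=\E[\Lambda(X_i,Y_i)\mid\Pi=\tau]=\E_{\mu_\tau\otimes\nu_\tau}[\Lambda].
\]
Take logarithms, apply Lemma~\ref{lem:transport}, and average over $\tau\sim\Pi_0$. The first-order term vanishes, because conditional independence gives
\[
\E_\tau\ip{\bar\mu_\tau}{\bar\nu_\tau}=\E\ip{X_i}{Y_i}=0.
\]
Also, $\E_\tau\KL{\mu_\tau}\Gamma=\II(\Pi:X_i)$ and $\E_\tau\KL{\nu_\tau}\Gamma=\II(\Pi:Y_i)$. Therefore
\[
\KL{\Pi_0}{\Pi_i}=-\E_\tau\ln\frac{\Pi_i(\tau)}{\Pi_0(\tau)}\le\frac{2\rho^2}{1-\rho^2}\big(\II(\Pi:X_i)+\II(\Pi:Y_i)\big).
\]
The $2m$ vectors $X_1,Y_1,\ldots,X_m,Y_m$ are independent under $\D_0$. By Fact~\ref{fact:info}(3), the information terms sum over $i$ to at most $C\ln2$. The lemma follows since $\ln2\le3/4\le1-\rho^2$.
\end{proof}

The next form of this bound covers both detecting the planted block and locating it.

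\begin{lemma}\label{lem:events}
Consider a randomized protocol of cost $C$ on inputs $(X,Y)$. Let $E_1,\ldots,E_m$ be events determined by its transcript and coins, such that
\[
\frac1m\sum_{i=1}^m\big(\PP_{\D_i}(E_i)-\PP_{\D_0}(E_i)\big)\ge\frac14.
\]
Then $C\ge m/(16\rho^2)=\Omega\big(d/(\sqrt\delta\log d)\big)$.
\end{lemma}
\begin{proof}
Fix the coins so that the hypothesis still holds. By Pinsker's inequality, concavity of the square root, and Lemma~\ref{lem:direct},
\[
\frac14\le\frac1m\sum_{i=1}^m\sqrt{\KL{\Pi_0}{\Pi_i}/2}\le\sqrt{\rho^2C/m}.
\]
Rearrange and use~\eqref{eq:count}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}\label{sec:proof}

We first turn $A$ and $B$ into data points, without communication. If $\|A\|\le3/4$, Alice lets $P$ be $(I+A)^{1/2}$ with entries rounded to the nearest multiple of $d^{-4}$. Otherwise she takes $P=I$. Bob forms $Q$ from $B$ in the same way. Multiplying by $d^4$ makes the entries integers and does not affect any of the three tasks, so we ignore this scaling.

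On a typical input, $\Sigma=P^\top P+Q^\top Q$ has the same block structure as $A+B$, and
\begin{equation}\label{eq:sigma}
\|\Sigma-(2I+A+B)\|\le6d^{-3}\le\delta/2.
\end{equation}
By Lemma~\ref{lem:spectrum}, the planted block of $\Sigma$, if there is one, has largest eigenvalue at least $3+2.5\delta$. All other blocks have largest eigenvalue at most $3+1.5\delta$. In all cases $\lambda_1(\Sigma)\le4$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For (a) and (b), let $\delta$ be the smallest power of $1/2$ that is at least $\max\{10\eps,\delta_{\min}\}$. It is admissible, and the bound of Lemma~\ref{lem:events} is then the one claimed. It remains to choose the events.

\emph{Task (a).} On a typical input, a correct estimate has error at most $4\eps\le0.4\delta$. Let every $E_i$ be the event $\hat\lambda>3+2\delta$. Then $\PP_{\D_i}(E_i)\ge2/3-o(1)$ and $\PP_{\D_0}(E_i)\le1/3+o(1)$, so Lemma~\ref{lem:events} applies.

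\emph{Task (b).} Let $E_i$ be the event that more than half of the squared norm of $v$ lies in block $i$. These events are disjoint, so the average of $\PP_{\D_0}(E_i)$ is at most $1/m\le1/4$. Now take a typical input from $\D_i$ and a correct output $v$. Let $\omega$ be the squared norm of $v$ outside block $i$. Then
\[
\lambda_1(\Sigma)-4\eps\le v^\top\Sigma v\le\lambda_1(\Sigma)-\omega\delta,
\]
so $\omega\le0.4$. Hence $\PP_{\D_i}(E_i)\ge2/3-o(1)$, and Lemma~\ref{lem:events} applies.

\emph{Task (c).} Consider any admissible $\delta$, and note that $b\ge\ln d\ge b_0$. Under $\D_i$, apply Proposition~\ref{prop:gap} to the planted block. The two rounding steps move each eigenvalue by at most $8d^{-3}$ in total. So with probability $0.99-o(1)$, the input is typical and
\[
\lambda_1(\Sigma)-\lambda_2(\Sigma)\ge\min\{\delta,\ c_0b^{-2/3}-16d^{-3}\}\ge\frac{c_1\delta}{\ln^{2/3}d}
\]
for a constant $c_1>0$.

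Let $K_1=\max\{4/c_1,(8K)^{2/3}\}$, and take $\delta$ to be the smallest power of $1/2$ that is at least $K_1\gamma\ln^{2/3}d$. The range of $\gamma$ makes $\delta$ admissible. On the event above, the gap is at least $4\gamma\ge\gamma\lambda_1(\Sigma)$, and $u$ is supported in block $i$. A correct output then triggers the event $E_i$ from task (b). Thus $\PP_{\D_i}(E_i)\ge0.66-o(1)$, and Lemma~\ref{lem:events} gives $\Omega(d/(\sqrt\gamma\log^{4/3}d))$.

The streaming bounds follow from the simulation in Section~2.1.
\end{proof}

\subsection{An $\eps$-Approximation Algorithm for Streaming PCA}\label{sec:alg}

Let $T_t$ and $U_t$ be the Chebyshev polynomials of the first and second kind. On $[-1,1]$ we have $|T_t|\le1$ and $|U_t|\le t+1$. For $x\ge1$, the value $T_t(x)$ is nondecreasing in $t$, and
\[
0\le U_t(x)\le(t+1)T_t(x),\qquad T_t(x)\ge\tfrac12\big(1+\sqrt{x-1}\big)^t.
\]
Given a symmetric matrix $L$ and a vector $z_0$, the \emph{rounded recurrence} is
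\[
z_1=Lz_0+e_1,\qquad z_{t+1}=2Lz_t-z_{t-1}+e_{t+1},
\]
where the $e_t$ are rounding errors. By induction,
\begin{equation}\label{eq:cheb}
z_t=T_t(L)z_0+\sum_{s=1}^tU_{t-s}(L)e_s.
\end{equation}

Assume $\Sigma\ne0$, as one pass can check this. Since $\Sigma$ is an integer positive semidefinite matrix, $1\le\lambda_1(\Sigma)\le\mathrm{tr}\,\Sigma=\mathrm{poly}(d)$. Let $\eta\in(\eps/6,\eps/3]$ be a power of $1/2$, and let $k=\lceil8\ln d/\sqrt\eta\rceil$. Draw $g$ once, as in Fact~\ref{fact:start}.

\begin{mdframed}
\textbf{Algorithm 1.} A test for a threshold $\theta\ge1/2$.
\begin{enumerate}
\item Run $k$ steps of the rounded recurrence with $L=\Sigma/\theta$ and $z_0=g$. Round coordinates to multiples of $1/(2dk^2)$.
\item As soon as $\|z_t\|\ge d^3$, \emph{accept} and return $z_t$. If this never happens, \emph{reject}.
\end{enumerate}
\end{mdframed}

\begin{lemma}\label{lem:test}
If the test accepts, then $\lambda_1(\Sigma)>\theta$ and $z_t^\top\Sigma z_t\ge(1-\eta)\theta\|z_t\|^2$. If $\lambda_1(\Sigma)\ge(1+\eta)\theta$ and $|\ip ug|\ge1$ for a top unit eigenvector $u$, then the test accepts.
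\end{lemma}
\begin{proof}
Each error has $\|e_s\|\le1/(2k^2)$. By~\eqref{eq:cheb}, the projection of $z_t$ onto the eigenspaces of $\Sigma$ with eigenvalue at most $\theta$ has norm at most $d^{3/2}+1/2$. On acceptance, this projection carries at most a $4d^{-3}\le\eta$ fraction of $\|z_t\|^2$. This proves the first claim.

For the second, let $x=\lambda_1(\Sigma)/\theta\ge1+\eta$. If the test reaches step $k$, then~\eqref{eq:cheb} gives
\[
|\ip u{z_k}|\ge T_k(x)\big(|\ip ug|-\tfrac12\big)\ge\tfrac14(1+\sqrt\eta)^k\ge d^4/4\ge d^3.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Condition on $|\ip ug|\ge1$. By Lemma~\ref{lem:test}, the test accepts at $\theta=1/2$ and rejects at $\theta=\mathrm{tr}\,\Sigma$. Binary search over the multiples of $\eta/2$ uses $O(\log d)$ tests to find an accepted threshold $\theta$ whose successor $\theta+\eta/2\le(1+\eta)\theta$ is rejected. Then $\theta<\lambda_1(\Sigma)<(1+\eta)^2\theta$, so $\theta$ solves (a). The vector returned at $\theta$ has Rayleigh quotient at least $(1-\eta)\theta\ge(1-3\eta)\lambda_1(\Sigma)$, so it solves (b).

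All numbers involved have $O(\log d)$ bits. Each step computes $\Sigma z_t=\sum_ja_j\ip{a_j}{z_t}$ exactly in one pass, and only a constant number of vectors are stored. The total number of passes is $O(k\log d)$.
\end{proof}

\section{The Tradeoff for Linear Systems and Convex Optimization}

In the problem $\mathsf{Solve}_{d,\kappa}$, Alice and Bob hold symmetric $d\times d$ matrices $M_1$ and $M_2$ of norm at most $1$. Their sum $M$ satisfies $\kappa^{-1}I\preceq M\preceq I$. Both players know a vector $r$ with $\|r\|\le1$. All entries are rationals of $O(\log d)$ bits over a common denominator. The task is to output $x$ with $\|x-M^{-1}r\|\le d^{-3}$.

\begin{theorem}\label{thm:solve}
For $160\le\kappa\le d^{2/3}$, the communication complexity of $\mathsf{Solve}_{d,\kappa}$ is $\Tht(d\sqrt\kappa)$.
\end{theorem}

The individual matrices in this problem need not be positive semidefinite. In the next theorem, each player's own function is convex.

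\begin{theorem}\label{thm:convex}
Let $\kappa\ge10^6$. Suppose Alice and Bob hold least-squares objectives $f_1,f_2$ on $\R^{2d}$ with $O(\log d)$-bit coefficients, and the Hessian of $f_1+f_2$ has its eigenvalues in $[8/\kappa,8]$. Finding a point that minimizes $f_1+f_2$ up to additive error $d^{-8}$ requires $\Omt(d\cdot\min\{\kappa^{1/4},d^{1/3}\})$ bits.

Moreover, for two convex $1$-Lipschitz functions from $[0,1]^{2d}$ to $[0,1]$, finding a point that minimizes their sum up to additive error $d^{-12}$ requires $\Omt(d^{4/3})$ bits.
\end{theorem}

\subsection{Detecting the Planted Block with a Linear Solver}

Fix an admissible $\delta$, take $A$ and $B$ from Section~\ref{sec:dist}, and set
\begin{equation}\label{eq:shift}
M_1=\frac{(1+8\delta)I-A}4,\qquad M_2=-\frac B4,\qquad M=M_1+M_2.
\end{equation}
On typical inputs, Lemma~\ref{lem:spectrum} gives $\|M_1\|,\|M_2\|\le1$ and $(\delta/4)I\preceq M\preceq I$. It also shows that the least eigenvalue of $M$ is at least $7\delta/4$ under $\D_0$, and at most $5\delta/4$ under every other $\D_i$.

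\begin{lemma}\label{lem:solver}
Suppose a protocol of cost $C$ has the following property. For every typical input and every public $r\in d^{-4}\mathbb{Z}^d$ with $\|r\|\le1$, it outputs a point within $d^{-3}$ of $M^{-1}r$ with probability at least $2/3$. Then $C=\Omega\big(d/(\sqrt\delta\log^3d)\big)$.
\end{lemma}
\begin{proof}
We first reduce the failure probability. Run the protocol $O(\log d)$ times, and choose an output that is within $2d^{-3}$ of more than half of the outputs. With probability at least $1-1/d$, more than half of the runs are correct. In that case such an output exists, and any such output is within $3d^{-3}$ of $M^{-1}r$.

The players publicly draw $g$ as in Fact~\ref{fact:start} and set $z_0=g/d^2$, so that $\|z_0\|\le1$. They then repeat the following step at most $\lceil25\ln d\rceil$ times. They solve for the right-hand side $z_t$, multiply the result by $3\delta/2$, and round it to $d^{-4}\mathbb{Z}^d$ to obtain $z_{t+1}$. If $\|z_{t+1}\|>1$, they stop and report ``planted''. The total cost is $O(C\log^2d)$.

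On a typical input, all the solves succeed with probability $1-o(1)$. When they do,
\[
z_{t+1}=\tfrac{3\delta}2M^{-1}z_t+e_t,\qquad\|e_t\|\le2d^{-3}.
\]

Under $\D_0$, the matrix $\frac{3\delta}2M^{-1}$ has norm at most $6/7$. So $\|z_{t+1}\|\le6/7+2d^{-3}<1$ at every step, and the players never report ``planted''.

Under $\D_i$, this matrix has a unit eigenvector $u$ with eigenvalue at least $6/5$. Put $\alpha_t=|\ip u{z_t}|$. By Fact~\ref{fact:start}, $\alpha_0\ge d^{-2}$ with probability $1-o(1)$. Whenever $\alpha_t\ge d^{-2}$, we have
\[
\alpha_{t+1}\ge1.2\alpha_t-2d^{-3}\ge1.1\alpha_t.
\]
Since $1.1^{25\ln d}>d^2$, the players report ``planted''.

Apply Lemma~\ref{lem:events}, with every $E_i$ being the event of this report.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solve}]
For the lower bound, let $\delta$ be the smallest power of $1/2$ that is at least $\max\{4/\kappa,\delta_{\min}\}$. It is admissible, and $1/\delta=\Omt(\kappa)$. On typical inputs, the matrices~\eqref{eq:shift} satisfy the promise of $\mathsf{Solve}_{d,\kappa}$, so Lemma~\ref{lem:solver} applies.

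The upper bound is Chebyshev iteration. We may round $\kappa$ up to an integer. Let $\ell$ be an affine map from $[1/\kappa,1]$ onto $[-1,1]$. For a suitable $k=O(\sqrt\kappa\log d)$, the polynomial
\[
q(\lambda)=\frac1\lambda\left(1-\frac{T_k(\ell(\lambda))}{T_k(\ell(0))}\right)
\]
is within $d^{-4}$ of $1/\lambda$ on $[1/\kappa,1]$. It is bounded there by $2\kappa$, so its coefficients in the basis $T_t\circ\ell$ are at most $4\kappa$ in absolute value.

The players run the rounded recurrence with $L=\ell(M)$, $z_0=r$ and errors of norm at most $d^{-10}$. Each step costs $O(d\log d)$ bits. By~\eqref{eq:cheb}, they learn each $T_t(L)r$ with $t\le k$ to within $k^2d^{-10}$. Combining these vectors gives $q(M)r$ to within $d^{-4}$, and hence $M^{-1}r$ to within $d^{-3}$.
\end{proof}

\subsection{Communication Complexity of Convex Minimization}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
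Let $\delta$ be the smallest power of $1/2$ that is at least $\max\{24/\sqrt\kappa,\delta_{\min}\}$. It is admissible. Given the matrices~\eqref{eq:shift} and a public vector $r$, define functions of $w=(x,y)\in\R^{2d}$ by
\[
f_1(w)=\|M_1x-y\|^2,\qquad f_2(w)=\|M_2x+y-r\|^2.
\]
Alice knows $f_1$ and Bob knows $f_2$. Assume that the input is typical. The sum has minimum value $0$, attained at $w^\star=(M^{-1}r,\,M_1M^{-1}r)$.

We check the promise on the Hessian. It equals $2J^\top J$, where $Jw=(M_1x-y,\,M_2x+y)$. Since $\|M_1\|,\|M_2\|\le1$, we have $\|J\|\le2$. If $Jw=h=(h_1,h_2)$, then $x=M^{-1}(h_1+h_2)$ and $y=M_1x-h_1$. Hence
\begin{equation}\label{eq:inverse}
\|w\|\le2\|x\|+\|h_1\|\le\big(8\sqrt2/\delta+1\big)\|h\|\le(12/\delta)\|Jw\|.
\end{equation}
The eigenvalues of the Hessian therefore lie in $[\delta^2/72,8]\subseteq[8/\kappa,8]$.

Now $f_1(w)+f_2(w)=\|J(w-w^\star)\|^2$. If this value is at most $d^{-8}$, then~\eqref{eq:inverse} and $\delta\ge d^{-2/3}$ give
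\[
\|x-M^{-1}r\|\le12d^{2/3}d^{-4}\le d^{-3}.
\]
So a minimization protocol satisfies the hypothesis of Lemma~\ref{lem:solver}. This proves the first claim.

For the second claim, take $\kappa=d^{4/3}$. By~\eqref{eq:inverse}, $\|w^\star\|\le12/\delta\le d$. Substitute $w=d(2\xi-\mathbf 1)$ with $\xi\in[0,1]^{2d}$; the image of this cube contains $w^\star$. As functions of $\xi$ on the cube, $f_1$ and $f_2$ have values $O(d^3)$ and gradients of norm $O(d^{5/2})$. After division by $d^4$, they are convex, $1$-Lipschitz, and take values in $[0,1]$. Error $d^{-12}$ for the rescaled sum is error $d^{-8}$ for the original sum, so the same reduction gives $\Omt(d^{4/3})$.
\end{proof}

\appendix
\section{Tools from Information Theory and Gaussian Analysis}\label{app:tools}

\begin{fact}\label{fact:info}
The following properties of relative entropy and mutual information are standard.
\begin{enumerate}
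\item \emph{Variational inequality.} Let $\pi,\sigma$ be probability measures, and let $F>0$ be a function such that $\ln F$ is $\pi$-integrable. Then $\ln\E_\sigma[F]\ge\E_\pi[\ln F]-\KL\pi\sigma$.
\item \emph{Data processing.} If $X-G-G'-Y$ is a Markov chain, then $\II(X:Y)\le\II(G:G')$.
\item \emph{Superadditivity.} If $Z_1,\ldots,Z_k$ are independent and $\Pi$ takes at most $2^C$ values, then
\[
\sum_j\II(\Pi:Z_j)\le\II(\Pi:Z_1,\ldots,Z_k)\le C\ln2.
\]
\item \emph{Pinsker's inequality.} Every event $E$ satisfies $|\pi(E)-\sigma(E)|\le\sqrt{\KL\pi\sigma/2}$.
\end{enumerate}
\end{fact}

\begin{fact}\label{fact:gauss}
The following hold in every dimension $N$.
\begin{enumerate}
\item \emph{Talagrand's inequality~\cite{Tal96}.} If $\KL\mu\Gamma<\infty$, there is a coupling of $G\sim\Gamma$ and $X\sim\mu$ with $\E\|X-G\|^2\le2\,\KL\mu\Gamma$.
\item \emph{Gebelein's inequality.} If $G,G'$ are $\rho$-correlated and $\phi,\psi:\R^N\to\R^N$ are square-integrable under $\Gamma$, then
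\[
\big|\E\ip{\phi(G)}{\psi(G')}-\ip{\E\phi(G)}{\E\psi(G')}\big|\le\rho\sqrt{\E\|\phi(G)\|^2\,\E\|\psi(G')\|^2}.
\]
\end{enumerate}
\end{fact}

To see the second item, expand $\phi$ and $\psi$ in the orthonormal Hermite basis, with vector coefficients $\hat\phi_\alpha$ and $\hat\psi_\alpha$. The left side equals $\big|\sum_{\alpha\ne0}\rho^{|\alpha|}\ip{\hat\phi_\alpha}{\hat\psi_\alpha}\big|$, and the Cauchy--Schwarz inequality gives the bound.

\end{document}
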